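\documentclass[11pt]{amsart}
\usepackage{mathptmx}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin*}{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Id}{Id}

\title{On Calder\'on's problem for elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Calder\'on's problem for strongly elliptic systems of any rank and any even order, without assuming that the principal symbol is scalar or comes from a metric. Suppose that the data are real-analytic and that the complex characteristic cone at one boundary point is normal, as it is for a generic symbol in every dimension $n\geqslant 3$. We prove that the Dirichlet-to-Neumann map near this point determines the manifold, the vector bundle, and all coefficients of the system up to the natural gauge. Examples with non-homeomorphic base manifolds show that neither hypothesis can be dropped.
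\end{abstract}

\maketitle

\section{Statement and discussion of results}

\subsection{Introduction}
In its geometric form, Calder\'on's problem asks whether an elliptic equation, together with the manifold that carries it, is determined by the boundary values of its solutions. The general answers known so far concern operators built from a Riemannian metric. For the Laplace--Beltrami operator of a real-analytic metric they are due to Lee and Uhlmann~\cite{LeU}, Lassas and Uhlmann~\cite{LaU}, and Lassas, Taylor and Uhlmann~\cite{LTU}. Gabdurakhmanov and Kokarev~\cite{GK}, whose paper is our starting point, treated the connection Laplacian and recovered the vector bundle as well.

Among elliptic systems these operators are exceptional. The principal symbol of a typical system is not scalar, and its characteristic cone is not a quadric. Anisotropic elasticity is the classical example. For such a system there are no boundary normal coordinates, and there is no usable formula for the symbol of the Dirichlet-to-Neumann map.

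In this paper we solve the real-analytic Calder\'on problem for generic strongly elliptic systems of any rank and any even order, in all dimensions $n\geqslant 3$. The manifold and the bundle are unknown, and the measurements are made on an arbitrarily small part of the boundary. The genericity assumption is an explicit algebraic condition on the principal symbol of one of the two systems at a single point.

\subsection{Main result}
Let $M$ be a compact connected $n$-dimensional manifold with non-empty boundary, and let $E$ be a real vector bundle of rank $r$ over $M$. By a {\em system of order $2m$}, where $m\geqslant 1$, we mean a bilinear form $\fa$ on sections of $E$ obtained by integrating a density-valued bilinear form on $m$-jets. Locally it is written as
$$
\fa(u,v)=\int\sum_{\abs{\alpha},\abs{\beta}\leqslant m}a_{\alpha\beta}(x)\,\partial^\alpha u\cdot\partial^\beta v\,dx .
$$
We do not assume that $\fa$ is symmetric. Integration by parts defines an operator $P$ whose principal part is $A(x,\partial)$, where
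$$
A(x,\xi)=(-1)^m\sum_{\abs{\alpha}=\abs{\beta}=m}a_{\alpha\beta}(x)\xi^{\alpha+\beta}.
$$
The {\em Dirichlet data} $\gamma u$ of a section $u$ are its $(m-1)$-jet along $\partial M$.

Two assumptions are in force throughout. First, the system is strongly elliptic: the symmetric part of $(-1)^mA(x,\xi)$ is positive definite for real $\xi\ne0$. Second, the Dirichlet problem $Pu=0$, $\gamma u=f$ is uniquely solvable. We denote its solution by $u_f$. For an open set $\Sigma\subset\partial M$ the {\em Dirichlet-to-Neumann map} is the bilinear form
$$
\Lambda_\Sigma(f,h)=\fa(u_f,v),\qquad\text{where }\gamma v=h,
$$
on smooth Dirichlet data compactly supported in $\Sigma$.

Now consider two systems $(M_i,E_i,\fa_i)$ of order $2m$ and open sets $\Sigma_i\subset\partial M_i$. A {\em boundary identification} $\phi$ is an isomorphism between the bundles of $(m-1)$-jets over $\Sigma_1$ and $\Sigma_2$ that covers a diffeomorphism $\psi:\Sigma_1\to\Sigma_2$ and is induced, near every point, by a local vector bundle isomorphism from $E_1$ to $E_2$. For second order systems it is simply an isomorphism $E_1|_{\Sigma_1}\to E_2|_{\Sigma_2}$. We say that $\phi$ {\em intertwines} the Dirichlet-to-Neumann maps if $\Lambda_{\Sigma_2}(\phi_*f,\phi_*h)=\Lambda_{\Sigma_1}(f,h)$ for all $f$ and $h$.

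\begin{defin*}
A homogeneous polynomial on $\C^n$ is called {\em normal} if its set of critical points has codimension at least three. A system is {\em of normal type} at $x_0\in M$ if for $x$ near $x_0$ there is a homogeneous polynomial $p(x,\xi)$ in $\xi$, as regular in $x$ as the system, such that
\begin{itemize}
\item[(i)] $p$ divides $\det A$, and the matrix $pA^{-1}$ is polynomial in $\xi$;
\item[(ii)] the polynomial $p(x_0,\cdot)$ is normal.
\end{itemize}
\end{defin*}

By Serre's criterion, $p$ is normal precisely when it defines a reduced normal hypersurface. For $n=3$ this means that the projective curve $p=0$ is smooth, while for $n=2$ no elliptic system is of normal type. Condition~(i) is modelled on Dencker's systems of principal type~\cite{De}. It always holds with $p=\det A$. Operators of Laplace type, such as connection Laplacians, are of normal type for $n\geqslant3$, with $p=\abs{\xi}_g^2$.

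\begin{theorem}
\label{t1}
Let $(M_i,E_i,\fa_i)$, where $i=1,2$, be real-analytic systems of order $2m$, and let $\Sigma_i\subset\partial M_i$ be connected open sets. Suppose that a real-analytic boundary identification $\phi$ intertwines $\Lambda_{\Sigma_1}$ and $\Lambda_{\Sigma_2}$, and that for some point $x_0\in\Sigma_1$ one of the following holds:
\begin{itemize}
\item[(a)] the polynomial $\det A_1(x_0,\cdot)$ is normal;
\item[(b)] the two systems are of normal type at $x_0$ and $\psi(x_0)$ respectively.
\end{itemize}
Then there are a real-analytic diffeomorphism $\Psi:M_1\to M_2$ and real-analytic vector bundle isomorphisms $\Phi,\Phi':E_1\to E_2$, both covering $\Psi$ and inducing $\phi$ over $\Sigma_1$, such that
\begin{equation}
\label{gauge}
\fa_2(\Phi_*u,\Phi'_*v)=\fa_1(u,v)
\end{equation}
whenever $\gamma v$ is supported in $\Sigma_1$. If both systems are symmetric, then $\Phi'=\Phi$.
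\end{theorem}

Conversely, relation~\eqref{gauge} implies that $\phi$ intertwines the Dirichlet-to-Neumann maps, so the theorem describes the ambiguity exactly. In case~(a) no algebraic condition is imposed on the second system. This case covers, for example, scalar operators whose symbol at $x_0$ is $\xi_1^4+\dots+\xi_n^4$. The next statement shows that it is the generic case.

\begin{prop}
\label{generic}
Let $n\geqslant3$, and let $\mathcal S$ be the vector space of all real $r\times r$ symbols of degree $2m$, or of all symmetric ones, or of the symbols of linear anisotropic elasticity. Then $\det A$ is normal for all $A\in\mathcal S$ outside a proper algebraic subset.
\end{prop}

Without the hypotheses of Theorem~\ref{t1}, even the topology of the base cannot be recovered.

\begin{theorem}
\label{t2}
For every $n\geqslant3$ there are compact $n$-manifolds $M_1$ and $M_2$ with non-isomorphic fundamental groups, carrying symmetric second order systems of rank two whose Dirichlet-to-Neumann maps agree on the whole boundary. Any one of the following can be arranged in addition:
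\begin{itemize}
\item[(i)] both systems are real-analytic, and at some boundary point the critical sets of $\det A_1$ and $\det A_2$ have codimension two;
\item[(ii)] both systems are real-analytic, and the first is a connection Laplacian;
\item[(iii)] both systems are smooth, and of Laplace type near the boundary.
\end{itemize}
\end{theorem}

Thus codimension three cannot be replaced by codimension two in case~(a). In case~(b) the hypothesis is needed for both systems, and analyticity cannot be replaced by smoothness.

We now discuss related work. For operators of Laplace type, analyticity has recently been removed in the preprints~\cite{O1} for metrics, \cite{O2} for unitary connections on a trivial bundle of rank two, and~\cite{CFKU} for magnetic Schr\"odinger operators. Those proofs continue a mixed Green kernel along shrinking geodesic spheres, and depend on the characteristic cone being the null cone of a metric. Earlier results on connections are due to Ceki\'c~\cite{Cek}.

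For non-scalar symbols the literature is mostly about elasticity. Smooth isotropic media in three dimensions are treated in~\cite{O3}. Boundary determination for isotropic and transversely isotropic media is studied in~\cite{NU,NTU}, and piecewise constant anisotropic media in~\cite{CHN}. The boundary values of a generic stiffness tensor are recovered from dynamical data in~\cite{ISSW}. Linearised problems at real-analytic backgrounds are considered in~\cite{BLU}. We have not found in the literature a result that recovers the manifold or the bundle for an elliptic system with a general symbol.

We do not settle the smooth problem for systems that are of normal type at every point. For smooth coefficients we prove only that the Taylor series at the boundary is determined up to gauge, see Theorem~\ref{bdry}.

The proof of Theorem~\ref{t1} uses several known ideas. Testing with oscillating boundary data goes back to Kohn and Vogelius~\cite{KV}. Algebraic continuation along a characteristic variety was used for slowness surfaces in~\cite{HILV}. Quotients of solutions serve as coordinates in~\cite{LLS22,CFKU}, and the normalisation by solutions of both $P$ and its transpose appears in~\cite{CFKU}. The global argument follows the embedding methods of~\cite{LTU,LLS20,GK,CLLT}.

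Two ingredients replace the missing metric. The first is algebraic. Boundary measurements pair only decaying characteristic roots with growing ones, but on a normal cone every pair of roots can be continued to a pair of this kind. Division of matrix polynomials then shows that an undetectable perturbation is a gauge transformation. The second is a boundary defining function built intrinsically from solutions. It prevents an interior point of one manifold from being matched with a boundary point of the other.

\subsection{Organisation of the paper}
Section~\ref{prems} contains notation and the facts about characteristic roots that we need. In Section~\ref{local} we determine the system near the boundary, and in Section~\ref{global} we complete the proof of Theorem~\ref{t1}. Theorem~\ref{t2} is proved in Section~\ref{examples}. The proofs of Proposition~\ref{generic} and of the auxiliary lemmas are postponed to Section~\ref{auxs}.

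\section{Preliminaries}
\label{prems}

\subsection{Notation}
In a boundary chart we write $x=(x',t)$, where $t=x_n\geqslant0$, and $\xi=(\xi',\tau)$. The standard basis of $\C^n$ is $e_1,\dots,e_n$. Sections are complexified when convenient, and all pairings are bilinear. If $u$ or $v$ has compact support in the chart, possibly meeting the boundary, then
\begin{equation}
\label{green}
\fa(u,v)=\int Pu\cdot v\,dx+\sum_{j=0}^{m-1}\int_{t=0}N_ju\cdot\partial_t^jv\,dx'.
\end{equation}
The operators $P$ and $N_j$ are uniquely determined by $\fa$. The order of $N_j$ is $2m-1-j$, and its coefficient at $\partial_t^{2m-1-j}$ is $\pm A(x,e_n)$, with a sign that depends only on $m$ and $j$. Since this matrix is invertible, prescribing the {\em Cauchy data} $(\gamma u,Nu)$ is equivalent to prescribing $\partial_t^ju|_{t=0}$ for $j<2m$.

The transposed form $(u,v)\mapsto\fa(v,u)$ defines the operator $P^\top$. We denote the solution of its Dirichlet problem by $v_h$. Then $\Lambda_\Sigma(f,h)=\fa(u,v_h)$ for any $u$ with $\gamma u=f$.

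We use the following standard facts for both $P$ and $P^\top$. By G\aa rding's inequality and the Fredholm alternative, $P:H^m_0\to H^{-m}$ is an isomorphism. If the system is real-analytic, then weak solutions of $Pu=0$ are real-analytic in the interior, and up to any open part of the boundary on which $\gamma u=0$, see~\cite{MN}. This has the following consequence:
\begin{itemize}
\item[(H)] if $w$ is of class $H^m$ in a connected boundary chart, $\gamma w=0$, and $\fa(w,v)=0$ for all smooth $v$ with compact support in the chart, then $w=0$.
\end{itemize}
Indeed, the extension of $w$ by zero across the boundary is a weak solution, and hence is real-analytic. Finally, by the Cauchy--Kovalevskaya theorem, any real-analytic Cauchy data are those of a local solution.

\subsection{Characteristic roots}
Suppose that a system is of normal type at a boundary point. Normality is an open condition on a polynomial, since it says that some three-dimensional subspace meets the critical cone only at the origin. We may therefore assume that $p(x,\cdot)$ is normal throughout the chart. By ellipticity we may also take $p$ monic in $\tau$. In this subsection we fix $x$ and omit it from the notation.

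A normal polynomial has no repeated factors, so the discriminant of $p$ with respect to $\tau$ is a non-zero polynomial in $\xi'$. We call $\xi'\in\C^{n-1}$ {\em regular} if the discriminant does not vanish at $\xi'$. Regular covectors form a connected open set. For such a covector let $\tau_1,\dots,\tau_d$ be the roots of $p(\xi',\cdot)$, and set
$$
K_j=\ker A(\xi',\tau_j),\qquad K_j^*=\ker A(\xi',\tau_j)^\top .
$$
These spaces are non-zero because $p$ divides $\det A$. If $\xi'=i\theta$ with $\theta$ real and non-zero, then no root is purely imaginary.

\begin{lemma}
\label{roots}
In the notation above the following statements hold.
\begin{itemize}
\item[(i)] For regular $\xi'$ the solutions of $A(\xi',\partial_t)U=0$ are the sums of the exponentials $e^{\tau_jt}a$, where $a\in K_j$. The dimensions of $K_j$ and $K_j^*$ are locally constant in $(x,\xi')$, and the pairing $b\cdot\partial_\tau A(\xi',\tau_j)a$ between $K_j^*$ and $K_j$ is non-degenerate.
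\item[(ii)] Let $F(\xi',\tau)$ be a matrix polynomial of degree less than $2m$ in $\tau$. If $F(\xi',\tau_j)K_j=0$ for all regular $\xi'$ and all $j$, then $F=0$.
\item[(iii)] Let $F(\xi',\tau,\sigma)$ be an $r\times r$ matrix polynomial, homogeneous of degree $2m+1$. Suppose that $b\cdot F(\xi',\tau_j,\tau_l)a=0$ for all regular $\xi'$, all $j$ and $l$, and all $a\in K_j$, $b\in K_l^*$. Then there are matrices $S$ and $S'$ of linear forms in $(\xi',\tau,\sigma)$ such that
$$
F=A(\xi',\sigma)S-S'A(\xi',\tau).
$$
\end{itemize}
\end{lemma}

The full strength of normality is used only in the next lemma.

\begin{lemma}
\label{normal}
In the notation above the following statements hold.
\begin{itemize}
\item[(i)] Let $S(\xi)$ be an $r\times r$ matrix of linear forms such that $S(\xi',\tau_j)$ acts on $K_j$ as a scalar, for all regular $\xi'$ and all $j$. Then $S(\xi)=\ell(\xi)\Id$ for a linear form $\ell$.
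\item[(ii)] Let $\tau$ and $\sigma$ be distinct roots over a regular covector $\xi'$. Then there is a path of regular covectors from $\xi'$ to a point of $i\R^{n-1}$ along which they continue to roots with $\operatorname{Re}\tau<0<\operatorname{Re}\sigma$.
\end{itemize}
\end{lemma}

A holomorphic function that vanishes on an open piece of $i\R^{n-1}$ vanishes near it in $\C^{n-1}$. Part~(ii) therefore gives a {\em continuation principle}: a holomorphic identity involving an ordered pair of roots, which holds at regular points of $i\R^{n-1}$ whenever $\operatorname{Re}\tau<0<\operatorname{Re}\sigma$, holds for all pairs of distinct roots over all regular covectors.

\subsection{Oscillating solutions}
We use the familiar boundary layer expansion in the following form. It holds for any smooth system.

\begin{lemma}
\label{layer}
Let $\theta\in\R^{n-1}\setminus\{0\}$, and let $g_0,\dots,g_{m-1}$ be smooth vector functions of $x'$ with compact support in the chart. Denote by $f_\lambda$ the Dirichlet data $\partial_t^ju|_{t=0}=\lambda^je^{i\lambda\theta\cdot x'}g_j$. For every $L$ there is a finite sum
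$$
u_\lambda=e^{i\lambda\theta\cdot x'}\chi_0(t)\sum_{j\geqslant0}\lambda^{-j}U_j(x',\lambda t)
$$
such that $\gamma u_\lambda=f_\lambda$ and $\|Pu_\lambda\|_{L^2}+\|u_\lambda-u_{f_\lambda}\|_{H^m}=O(\lambda^{-L})$ as $\lambda\to+\infty$. Here $\chi_0$ is a cut-off function equal to one near zero. The profiles $U_j(x',s)$ are smooth, compactly supported in $x'$, and rapidly decreasing in $s$ with all derivatives. The profile $U_0(x',\cdot)$ is the unique decaying solution of
$$
A(x',0,i\theta,\partial_s)U=0,\qquad \partial_s^jU(0)=g_j(x')\quad\text{for }j<m.
$$
\end{lemma}

\section{Determination near the boundary}
\label{local}

\subsection{The local result}
By an {\em admissible gauge} we mean a choice of boundary charts at $x_0$ and $\psi(x_0)$, together with two frames for each $E_i$, one for each argument of $\fa_i$. We require that the two frames of each bundle agree on the boundary, and that both resulting identifications of $E_1$ with $E_2$ induce $\phi$. Such a gauge exists by the definition of a boundary identification. In it both systems act on $\R^r$-valued functions on the same half-ball, which we shrink whenever necessary. We write
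$$
\fq=\fa_2-\fa_1,\qquad Q=P_2-P_1,\qquad L_j=N_{2,j}-N_{1,j}.
$$

\begin{theorem}
\label{bdry}
Assume the hypotheses of Theorem~\ref{t1}, but allow the systems and $\phi$ to be merely smooth. Then there is an admissible gauge in which all $L_j$ vanish and the coefficients of $Q$ vanish to infinite order at $t=0$. If the data are real-analytic, then the gauge can be chosen real-analytic, and $\fq=0$.
\end{theorem}

Expand the coefficients of $Q$ in Taylor series in $t$. To a term $c(x')t^l\partial^\alpha$ of $Q$ we assign the {\em depth} $2m-\abs{\alpha}+l$. To a term $c(x')\partial^\alpha$ of $L_j$ we assign the depth $2m-1-j-\abs{\alpha}$. The terms of depth zero are the differences of the principal parts at the boundary. For fixed $x'$ and $k\geqslant1$ set
\begin{equation}
\label{rho}
\rho_k(\xi,\kappa)=\sum_{Q}\frac{l!\,c\,\xi^\alpha}{\kappa^{l+1}}+\sum_j\sum_{L_j}c\,\xi^\alpha(-\tau-\kappa)^j ,
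\end{equation}
where the sums run over the terms of depth $k$ in the indicated operators.

Since $l\leqslant k$, the product $\kappa^{k+1}\rho_k$ is a matrix polynomial, homogeneous of degree $2m$. Its value at $\kappa=0$ is $k!\,\delta A(\xi)$, where $\delta A$ is the coefficient of $t^k$ in $A_2-A_1$. Moreover, if $\rho_k=0$, then all terms of depth $k$ vanish at $x'$. Indeed, negative powers of $\kappa$ come only from the first sum, and in the second sum $\xi$ and $\tau+\kappa$ are independent variables.

\begin{lemma}
\label{orth}
Suppose that there are no terms of depth less than $k$, where $k\geqslant1$, and write $A$ for the common value of $A_1$ and $A_2$ at $(x',0)$. Let $\theta\in\R^{n-1}\setminus\{0\}$ and $\operatorname{Re}\tau<0<\operatorname{Re}\sigma$. If $A(i\theta,\tau)a=0$ and $A(i\theta,\sigma)^\top b=0$, then
$$
b\cdot\rho_k(i\theta,\tau,\sigma-\tau)\,a=0 .
$$
\end{lemma}
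\begin{proof}
Apply Lemma~\ref{layer} to $P_1$ with frequency $\theta$, and to $P_2^\top$ with frequency $-\theta$. We obtain sections $u_\lambda$ and $v_\lambda$ with Dirichlet data $f_\lambda$ and $h_\lambda$, and leading profiles $U_0$ and $V_0$. Up to an arbitrarily high power of $\lambda^{-1}$, the number $\fa_i(u_\lambda,v_\lambda)$ equals $\Lambda_{\Sigma_i}(f_\lambda,h_\lambda)$ for both $i=1,2$. Hence $\fq(u_\lambda,v_\lambda)$ is negligible.

On the other hand, substitute $s=\lambda t$ in formula~\eqref{green} for $\fq$. A term of depth $k'$ contributes $O(\lambda^{2m-1-k'})$, and the coefficient of $\lambda^{2m-1-k}$ is the integral over $x'$ of
\begin{equation}
\label{lead}
\sum_Q\int_0^\infty s^l\,c\,(i\theta,\partial_s)^\alpha U_0\cdot V_0\,ds+\sum_j\sum_{L_j}c\,(i\theta,\partial_s)^\alpha U_0\cdot\partial_s^jV_0\Big|_{s=0}.
\end{equation}
The Dirichlet data of the profiles are arbitrary test functions of $x'$. Therefore~\eqref{lead} vanishes at each $x'$, for all decaying solutions of $A(i\theta,\partial_s)U_0=0$ and $A(i\theta,-\partial_s)^\top V_0=0$. It remains to take $U_0=e^{\tau s}a$ and $V_0=e^{-\sigma s}b$.
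\end{proof}

\subsection{Proof of Theorem~\ref{bdry}}
We first remove the terms of depth zero and fix the gauge. Then we show by induction that there are no terms of any depth.

\medskip
\noindent\underline{\em Step~1.} We claim that there is an admissible gauge with no terms of depth zero.

Fix $x'$, and let $N_i^0(\xi)$ be the column formed by the principal parts of the operators $N_{i,j}$. For every $\xi'\in\C^{n-1}$ the map
$$
U\longmapsto\big(\gamma U,\;N^0_i(\xi',\partial_t)U(0)\big)
$$
identifies the solutions of $A_i(\xi',\partial_t)U=0$ with $\C^{2mr}$. Under this identification $\partial_t$ becomes a matrix $B_i(\xi')$. It is polynomial in $\xi'$, because the passage from $(\partial_t^jU(0))_{j<2m}$ to Cauchy data is block triangular with constant invertible diagonal.

Take $f_\lambda$ as in Lemma~\ref{layer}, and let $h_\lambda$ have components $\lambda^je^{-i\lambda\theta\cdot x'}h_j$. By~\eqref{green},
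$$
\Lambda_{\Sigma_i}(f_\lambda,h_\lambda)=\lambda^{2m-1}\int N_i^0(i\theta,\partial_s)U_{i,0}(x',0)\cdot h(x')\,dx'+O(\lambda^{2m-2}),
$$
where $U_{i,0}$ is the leading profile for $P_i$. Thus for $\xi'=i\theta$ the Cauchy data of decaying solutions form the same subspace $\mathcal E(\theta)\subset\C^{2mr}$ for both systems. This subspace is invariant under $B_1$ and $B_2$.

By Lemma~\ref{roots} the matrix $B_1$ is diagonalisable at regular covectors. Let $\Pi_j$ be its spectral projections. If $\xi'=i\theta$ and $\operatorname{Re}\tau_j<0<\operatorname{Re}\tau_l$, then the invariance of $\mathcal E(\theta)$ gives $\Pi_lB_2\Pi_j=0$. By the continuation principle this holds for all $j\ne l$ and all regular $\xi'$. In other words, $B_2$ preserves each eigenspace of $B_1$.

We show that $B_2$ acts on each of them as a scalar. In case~(a) the eigenspaces are lines, and there is nothing to prove. In case~(b) it suffices to consider $\xi'$ that is regular for both systems. The spectral projections $\Pi'_l$ of $B_2$ commute with $\Pi_j$, so the products $\Pi_j\Pi_l'$ are projections, and their ranks do not change under continuation. Suppose that $\Pi_j\Pi'_l$ and $\Pi_j\Pi'_{l'}$ are both non-zero for some $l\ne l'$. By Lemma~\ref{normal} for the second system, we can continue to a point $i\theta$ where its $l$-th root has negative real part and its $l'$-th root has positive real part. After a small perturbation the path is regular for the first system too. At the end point the range of $\Pi_j$ meets $\mathcal E(\theta)$ non-trivially, and so is contained in it. Then $\Pi'_{l'}\Pi_j=0$, which is a contradiction.

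Hence for each regular $\xi'$ and each $j$ there is a number $\mu_j$ such that
\begin{equation}
\label{mu}
A_2(\xi',\mu_j)a=0,\qquad \gamma(e^{\mu_jt}a)=\gamma(e^{\tau_jt}a),\qquad N_2^0(\xi',\mu_j)a=N_1^0(\xi',\tau_j)a
\end{equation}
for all $a\in K_j$, where $\tau_j$ and $K_j$ refer to the first system. If $m\geqslant2$, the second relation gives $\mu_j=\tau_j$.

If $m=1$, write $N_i^0(\xi)=C_i\tau+N_i^0(\xi',0)$, where $C_i=\pm A_i(e_n)$. The third relation in~\eqref{mu} says that the real matrix of linear forms
$$
S(\xi)=C_2^{-1}\big(N_1^0(\xi)-N_2^0(\xi',0)\big)
$$
acts on $K_j$ as $\mu_j$. By Lemma~\ref{normal} it equals $(\alpha\tau+\beta\cdot\xi')\Id$. The formula for $S$ shows that $\alpha$ and $\beta$ are real and as regular in $x'$ as the data. Since $A_1(e_n)=\alpha A_2(e_n)$, we have $\alpha>0$. Now replace the coordinates on $M_2$ by $(x'+\beta(x')t,\ \alpha(x')t)$. This change is the identity on the boundary, so the gauge stays admissible and Cauchy data are unchanged. Its differential turns $e^{\xi'\cdot x'+\mu_jt}$ into $e^{\xi'\cdot x'+\tau_jt}$. In the new gauge, \eqref{mu} again holds with $\mu_j=\tau_j$.

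In both cases Lemma~\ref{roots}(ii) gives $N_2^0=N_1^0$, and in particular $A_2(e_n)=A_1(e_n)$. Then $A_2-A_1$ has degree less than $2m$ in $\tau$, and the same lemma gives $A_2=A_1$ at $t=0$. This proves the claim. It also shows that in case~(a) the second system is of normal type, so from now on we treat the two cases together.

\medskip
\noindent\underline{\em Step~2.} We fix the gauge by means of solutions. In the real-analytic case they are supplied by the Cauchy--Kovalevskaya theorem. In the smooth case we use Borel's lemma, and by a solution we mean a section that satisfies the equation to infinite order at $t=0$. Identities~\eqref{n1} and~\eqref{n2} below then hold up to the integral of the test section against a flat function, which does not affect their use.

Let $\epsilon$ be the first basis vector of $\R^r$. Let $U_1$ and $V_1$ be matrix solutions of $P_1$ and $P_1^\top$ equal to $\Id+O(t^{2m})$. For $l=1,\dots,n$ let $z_1^l$ be a solution of $P_1$ equal to $x_l\epsilon+O(t^{2m})$. Let $U_2$, $V_2$ and $z_2^l$ be solutions for the second system with the same Cauchy data as $U_1$, $V_1$ and $z_1^l$. Denote by $y_i^l$ the first component of $U_i^{-1}z_i^l$.

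Since the Dirichlet data agree, the differences $U_2-U_1$, $V_2-V_1$ and $y_2-y_1$ are $O(t^m)$. We also have $y_i=x+O(t^2)$. This is clear unless $i=2$ and $m=1$. In that case $L_0$ has order zero by Step~1, so sections with equal Cauchy data satisfy $\partial_tu_2=\partial_tu_1+W(x')u_1$ on the boundary, with a fixed matrix $W$. The factor $\Id+tW$ then cancels in $U_2^{-1}z_2^l$.

Take $y_i$ as coordinates on $M_i$, and the columns of $U_i$ and $V_i$ as frames for the first and second arguments of $\fa_i$. By the estimates above the new gauge is admissible, and the principal parts at the boundary are unchanged. In this gauge constant sections are solutions for both systems with equal Cauchy data, and the same is true for the transposed systems. By~\eqref{green},
\begin{equation}
\label{n1}
\fq(a,v)=0\quad\text{and}\quad\fq(u,b)=0
\end{equation}
for all constant $a$, $b$ and all $u$, $v$ with compact support in the chart. The sections $z^l_i$ now have the same Dirichlet data and the same first component $x_l$, and they satisfy
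\begin{equation}
\label{n2}
z_1^l=x_l\epsilon+O(t^2),\qquad \fa_2(z_2^l,v)=\fa_1(z_1^l,v).
\end{equation}

\medskip
\noindent\underline{\em Step~3.} Suppose that there are no terms of depth less than $k$, where $k\geqslant1$. We determine the form of $\rho_k$ at a fixed point $x'$.

Put $\kappa=\sigma-\tau$ and $F=\kappa^{k+2}\rho_k$. By Lemma~\ref{orth} and the continuation principle, $F$ satisfies the hypothesis of Lemma~\ref{roots}(iii) for distinct roots. It also does so for equal roots, being divisible by $\kappa$. Therefore
\begin{equation}
\label{div}
\kappa^{k+2}\rho_k(\xi,\kappa)=A(\xi+\kappa e_n)\big(S_0(\xi)+\kappa S_1\big)-\big(S_0'(\xi)+\kappa S_1'\big)A(\xi),
\end{equation}
where $S_0$, $S'_0$ are linear in $\xi$ and $S_1$, $S_1'$ are constant. The coefficients of $\kappa^0$ and $\kappa^1$ give
\begin{equation}
\label{coef}
AS_0=S_0'A,\qquad k!\,\delta A=(\partial_\tau A)S_0+AS_1-S_1'A .
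\end{equation}

We claim that $S_0$ is scalar. Fix a regular $\xi'$ and a root $\tau_j$. Let $\tau^{(i)}(t)$ be the root for the $i$-th system at the point $(x',t)$ that equals $\tau_j$ at $t=0$. By Lemma~\ref{roots}(i), any $a\in K_j$ and $b\in K_j^*$ extend to smooth families $a(t)$ and $b(t)$ with
$$
A_1(x',t,\xi',\tau^{(1)}(t))\,a(t)=0,\qquad A_2(x',t,\xi',\tau^{(2)}(t))^\top b(t)=0 .
$$
Pairing the first relation with $b(t)$, the second with $a(t)$, and subtracting, we obtain
$$
t^k\big(b\cdot\delta A\,a+O(t)\big)+\big(\tau^{(2)}(t)-\tau^{(1)}(t)\big)\big(b\cdot\partial_\tau A\,a+O(t)\big)=0 .
$$
A choice with $b\cdot\partial_\tau A\,a\ne0$ shows that $t^{-k}(\tau^{(1)}-\tau^{(2)})$ has a limit $\nu$ as $t\to0$. Consequently $b\cdot\delta A\,a=\nu\,b\cdot\partial_\tau A\,a$ for all $a$ and $b$.

By the first relation in~\eqref{coef}, $S_0$ preserves $K_j$. By the second, $b\cdot\partial_\tau A\,(S_0-k!\,\nu)a=0$. Since the pairing is non-degenerate, $S_0$ acts on $K_j$ as the scalar $k!\,\nu$. Now Lemma~\ref{normal} and~\eqref{coef} yield
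$$
S_0(\xi)=S_0'(\xi)=\ell(\xi)\Id
$$
for a linear form $\ell$, which depends on $x'$.

\medskip
\noindent\underline{\em Step~4.} We show that the normalisations of Step~2 force $S_1$, $\ell$ and $S_1'$ to vanish.

By the first identity in~\eqref{n1}, the terms of $Q$ and $L_j$ with $\alpha=0$ vanish. So $\rho_k(0,\kappa)=0$, and~\eqref{div} gives $S_1=0$. As $A$ has degree at least two, the part of $\rho_k$ that is linear in $\xi$ now equals $\kappa^{2m-k-2}\ell(\xi)A(e_n)$. In particular, $\ell$ depends smoothly on $x'$.

Let $\chi(x')$ be a test function, and take $v=\chi(x')\chi_0(t)e^{-\lambda t}b$ with $b$ constant. The leading contribution to $\fq(z_1^l,v)$ comes from the terms of depth $k$ with $\abs{\alpha}=1$. Comparing it with~\eqref{rho} and using~\eqref{n2}, we find
$$
\fq(z_1^l,v)=\lambda^{2m-k-2}\int\chi\,\ell(e_l)\;b\cdot A(e_n)\epsilon\,dx'+O(\lambda^{2m-k-3}).
$$
Set $w=z_2^l-z_1^l$. By~\eqref{n2} we have $\fa_2(w,v)=-\fq(z_1^l,v)$. Suppose that $w=t^jw_j(x')+O(t^{j+1})$. Since $\gamma w=0$,
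$$
\fa_2(w,v)=\int w\cdot P_2^\top v\,dx=j!\,\lambda^{2m-j-1}\int\chi\;b\cdot A(e_n)w_j\,dx'+O(\lambda^{2m-j-2}).
$$
Induction on $j$ shows that $w_j=0$ for $j\leqslant k$, and that $(k+1)!\,w_{k+1}=-\ell(e_l)\epsilon$. The first component of $w$ is zero, so $\ell(e_l)=0$ for every $l$. Thus $\ell=0$, and
$$
\rho_k=-\kappa^{-k-1}S_1'A(\xi).
$$

Finally, take $u=\chi(x')\chi_0(t)e^{-\lambda t}a$ with $a$ constant in the second identity of~\eqref{n1}. This gives
$$
0=\fq(u,b)=\lambda^{2m-1-k}\int\chi\;b\cdot\rho_k(-e_n,1)\,a\,dx'+O(\lambda^{2m-2-k}).
$$
Hence $S_1'A(e_n)=0$, and so $\rho_k=0$ at every $x'$. There are therefore no terms of depth $k$, and by induction no terms at all. If the data are real-analytic, then so are the changes of gauge in Steps~1 and~2, and the coefficients of $Q$ vanish identically.
\qed

\section{Continuation by solutions}
\label{global}

\subsection{Coordinates built from solutions}
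In this subsection $(M,E,\fa)$ is a real-analytic system, and $\Gamma\subset\partial M$ is a non-empty open set. We denote by $\mathcal D(\Gamma)$ the space of smooth Dirichlet data compactly supported in $\Gamma$. For $f\in\mathcal D(\Gamma)$ the section $t^{-m}u_f$ is real-analytic near every boundary point outside $\bar\Gamma$. The following version of the Runge property holds for $P^\top$ as well.

\begin{lemma}
\label{runge}
As $f$ ranges over $\mathcal D(\Gamma)$, the $1$-jets of $u_f$ at any finite set of interior points take arbitrary values. At any point of $\partial M\setminus\bar\Gamma$, the $1$-jet of the restriction of $t^{-m}u_f$ to the boundary takes arbitrary values.
\end{lemma}

Quotients of solutions therefore provide coordinates in the interior, and tangential coordinates at the boundary. They need not provide a normal coordinate: for the Laplacian on a half-space they are even in $t$. We obtain the missing coordinate from the symbol.

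Let $U$ and $V$ be $r$-tuples of real-analytic sections, viewed locally as matrices, and let $y$ be a real-analytic function. At points where $U$ and $V$ are frames and $dy\ne0$, define
\begin{equation}
\label{s:def}
q(x,\eta)=\abs{\det\big(V^\top A(x,\eta)U\big)}^{1/(2mr)},\qquad
s=\big(q(x,dy)^{\,n-2m}\,\omega(x)\big)^{-1/(2m)},
\end{equation}
where $\omega(x)$ is the Lebesgue measure of $\{\eta\in\R^n:q(x,\eta)\leqslant1\}$.

\begin{lemma}
\label{sfun}
The function $s$ is positive, real-analytic, and independent of the coordinates and frames used in~\eqref{s:def}. Suppose that near a boundary point $t^{-m}U$ and $t^{-m}V$ are real-analytic frames, and $y$ is real-analytic with $dy\ne0$. Then $s/t$ extends to a positive real-analytic function near this point.
\end{lemma}
\begin{proof}
By ellipticity $q$ is positive and real-analytic for $\eta\ne0$, and it is positively homogeneous of degree one. Hence $\omega=n^{-1}\int_{S^{n-1}}q^{-n}$ is positive and real-analytic, and so is $s$.

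The matrix $V^\top AU$ does not depend on frames, and it transforms as a density. Under a change of coordinates with absolute Jacobian $J$, the quantity $q(x,dy)$ is thus multiplied by $J^{1/(2m)}$, and $\omega$ by $J^{1-n/(2m)}$. These factors cancel in~\eqref{s:def}.

Multiplying both $U$ and $V$ by $t^m$ multiplies $q$ by $t$ and $\omega$ by $t^{-n}$. It therefore multiplies $s$ by $t$, which proves the last statement.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
Theorem~\ref{bdry} identifies the two systems over connected neighbourhoods $O_1$ of $x_0$ and $O_2$ of $\psi(x_0)$, which we may assume meet the boundaries inside $\Sigma_1$ and $\Sigma_2$. Choose a non-empty open set $\Gamma\subset\Sigma_1$ whose closure lies in $O_1$. For $f\in\mathcal D(\Gamma)$ let $u_f^1$, $v_f^1$ be the solutions for $P_1$, $P_1^\top$ with data $f$, and let $u_f^2$, $v_f^2$ be the solutions for $P_2$, $P_2^\top$ with data $\phi_*f$.

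By a {\em local equivalence} we mean a real-analytic diffeomorphism $\Psi$ between relatively open subsets of $M_1$ and $M_2$, together with real-analytic bundle isomorphisms $\Phi$ and $\Phi'$ covering it, with two properties. First, relation~\eqref{gauge} holds for sections compactly supported in the domain of $\Psi$ away from the boundary. This is a pointwise identity between the coefficients of $P_1$ and those of the pull-back of $P_2$. Second,
\begin{equation}
\label{match}
\Phi_*u_f^1=u_f^2\quad\text{and}\quad\Phi'_*v_f^1=v_f^2\qquad\text{for all }f\in\mathcal D(\Gamma).
\end{equation}
Let $Z\subset M_1\times M_2$ be the union of the graphs of all local equivalences. We show that $Z$ is the graph of a global one.

\medskip
\noindent\underline{\em Step~1.} The identification of $O_1$ with $O_2$ is a local equivalence. Indeed, in the gauge of Theorem~\ref{bdry} the two forms coincide, and $w=u_f^1-u_f^2$ has zero Dirichlet data. For every $v$ with compact support in the chart,
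$$
\fa_1(w,v)=\Lambda_{\Sigma_1}(f,\gamma v)-\Lambda_{\Sigma_2}(f,\gamma v)=0 .
$$
So $w=0$ by~(H). The same argument applies to $v_f^1-v_f^2$.

\medskip
\noindent\underline{\em Step~2.} Both projections of $Z$ are injective. Suppose that two local equivalences differ at some point. Then they differ at a nearby interior point $x$, which they send to distinct interior points $y$ and $y'$. By~\eqref{match}, $u_f^2(y)=0$ if and only if $u_f^2(y')=0$. This contradicts Lemma~\ref{runge}. The other projection is treated in the same way.

The values of the solutions span every interior fibre. Hence the maps $\Phi$ and $\Phi'$ of two local equivalences also agree on their common domain.

\medskip
\noindent\underline{\em Step~3.} The set $Z$ is closed. Let $(x_1,x_2)$ be the limit of a sequence in $Z$. If $x_1\in O_1$ or $x_2\in O_2$, then this point lies in $Z$ by Steps~1 and~2. Otherwise all the solutions $u_f^i$ and $v_f^i$ are real-analytic in a fixed neighbourhood of $x_i$.

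Choose $2r+n$ elements of $\mathcal D(\Gamma)$. On each $M_i$, use the first $r$ to form a tuple $U_i$ of solutions of $P_i$, and the next $r$ to form a tuple $V_i$ of solutions of $P_i^\top$. For the remaining elements $f_1,\dots,f_n$, let $y_i^l$ be the first component of $U_i^{-1}u_{f_l}^i$. We require the following for $i=1,2$.
\begin{itemize}
\item If $x_i$ is an interior point, then $U_i$ and $V_i$ are frames at $x_i$, and $dy_i^1,\dots,dy_i^n$ are linearly independent there.
\item If $x_i$ is a boundary point, then $t^{-m}U_i$ and $t^{-m}V_i$ are frames at $x_i$, and $y_i^1,\dots,y_i^{n-1}$ restrict to coordinates on the boundary near $x_i$.
\end{itemize}
Such a choice exists. By Lemma~\ref{runge}, some finite-dimensional subspace of $\mathcal D(\Gamma)$ maps onto each of the jet spaces involved. For data from this subspace, the requirement at each of the two points fails only within a proper algebraic subset.

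Let $s_i$ be the function~\eqref{s:def} built from $U_i$, $V_i$ and $y_i^1$. By~\eqref{match} and Lemma~\ref{sfun}, near $(x_1,x_2)$ every local equivalence carries $U_1$, $V_1$, $y_1^l$, $s_1$ to $U_2$, $V_2$, $y_2^l$, $s_2$. Passing to the limit, we get $y_1^l(x_1)=y_2^l(x_2)$ and $s_1(x_1)=s_2(x_2)$. Since $s_i$ vanishes exactly on the boundary, the points $x_1$ and $x_2$ are either both interior points or both boundary points.

Set $Y_i=(y_i^1,\dots,y_i^n)$ in the first case, and $Y_i=(y_i^1,\dots,y_i^{n-1},s_i)$ in the second. By Lemma~\ref{sfun}, $Y_i$ is a real-analytic chart at $x_i$ in either case. On a small connected neighbourhood of $x_1$ define
$$
\Psi=Y_2^{-1}\circ Y_1,\qquad \Phi=(U_2\circ\Psi)\,U_1^{-1},\qquad \Phi'=(V_2\circ\Psi)\,V_1^{-1}.
$$
In the boundary case $\Phi$ and $\Phi'$ are real-analytic isomorphisms up to the boundary, because $s_i^{-m}U_i$ and $s_i^{-m}V_i$ are frames and $s_2\circ\Psi=s_1$.

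Any local equivalence whose graph passes close enough to $(x_1,x_2)$ agrees with this triple on a non-empty open set. The identities that define a local equivalence are real-analytic, so they hold for $(\Psi,\Phi,\Phi')$ on the whole neighbourhood. Thus $(x_1,x_2)\in Z$.

\medskip
\noindent\underline{\em Step~4.} The projections of $Z$ to $M_1$ and $M_2$ are non-empty and open, and by Step~3 they are compact. So both are onto. By Step~2 the local equivalences glue to a real-analytic diffeomorphism $\Psi:M_1\to M_2$ and isomorphisms $\Phi,\Phi':E_1\to E_2$. These induce $\phi$ near $x_0$, and hence, by analyticity, on the connected set $\Sigma_1$.

Now apply~\eqref{green} to the difference of the two sides of~\eqref{gauge}. Its interior operator vanishes everywhere. Its boundary operators are real-analytic and vanish near $x_0$, so they vanish on $\Sigma_1$. This proves~\eqref{gauge}. If both systems are symmetric, then $v_f^i=u_f^i$, and~\eqref{match} gives $\Phi'=\Phi$.
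\qed

\section{Systems with reducible characteristic cone}
\label{examples}

\subsection{The construction}
We push one scalar operator forward along two different covering maps. The use of a common covering is in the spirit of Sunada's construction~\cite{Su}.

On the torus $T=\R^n/\mathbb Z^n$ consider the free involutions
$$
\iota_1(x)=(x_1+\tfrac12,x_2,x_3,\dots,x_n),\qquad \iota_2(x)=(x_1+\tfrac12,-x_2,-x_3,x_4,\dots,x_n).
$$
Both exchange the open balls $D$ and $D'$ of radius $1/10$ centred at $0$ and $e_1/2$. Set $X=T\setminus(D\cup D')$ and $M_i=X/\iota_i$. Since $n\geqslant3$, the fundamental group of $M_i$ is that of $T/\iota_i$. It is abelian for $i=1$. It is not abelian for $i=2$, because a lift of $\iota_2$ conjugates the translation by $e_2$ to its inverse.

Let $E_i$ be the rank two bundle over $M_i$ whose fibre consists of the functions on the corresponding fibre of $X\to M_i$. Its sections are the functions on $X$. The Dirichlet integral of a metric $g$ on $X$ defines a symmetric second order system $\fa_{i,g}$ on $E_i$, with a uniquely solvable Dirichlet problem. Locally it is the direct sum of the scalar systems on the two sheets. We identify $\partial M_i$ with $\partial D$, and trivialise $E_i$ over it by $u\mapsto(u(x),u(\iota_ix))$.

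Suppose that $F$ is a diffeomorphism of $X$ such that
\begin{equation}
\label{F}
F(x)=x\quad\text{and}\quad F(\iota_2x)=\iota_1x\qquad\text{for all }x\in\partial D .
\end{equation}
Then $u\mapsto u\circ F$ sends sections of $E_1$ to sections of $E_2$ with the same boundary values, and it carries $\fa_{1,g}$ to $\fa_{2,F^*g}$. These two systems therefore have the same Dirichlet-to-Neumann map.

\subsection{Proof of Theorem~\ref{t2}}
Condition~\eqref{F} says that $F$ is the identity on $\partial D$, and the rotation by $\pi$ in the $(x_2,x_3)$-plane on $\partial D'$. To construct such a map, rotate the spheres centred at $e_1/2$ by an angle that decreases smoothly from $\pi$ to $0$ as the radius grows from $1/10$ to $1/5$, and is constant near both ends. For the flat metric $g$ we then have $F^*g=g$ near $\partial X$. This proves~(iii).

To make $F$ real-analytic, write $F(x)=x+w(x)$, where $w:X\to\R^n$ is smooth and has real-analytic boundary values. Let $h$ be the harmonic extension of these values. Let $\varrho$ solve $-\Delta\varrho=1$ with zero boundary values. Both functions are real-analytic on $X$, and by Hopf's lemma $\varrho$ is a boundary defining function. Hence $w=h+\varrho\,w'$ with $w'$ smooth. Replace $w'$ by a trigonometric polynomial close to it in $C^1$. The resulting map is real-analytic, is $C^1$-close to $F$, and equals $F$ on $\partial X$. It is therefore a diffeomorphism of $X$ satisfying~\eqref{F}.

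For the flat metric $g$, the system $\fa_{1,g}$ is the connection Laplacian of a flat orthogonal connection. This proves~(ii).

For~(i), choose a real-analytic metric $g$ such that $g$ and $\iota_1^*g$ induce non-proportional metrics on $\partial D$ at some point. By~\eqref{F} the metrics $F^*g$ and $\iota_2^*F^*g$ induce the same pair. At this point each $\det A_i$ is a product of two non-proportional non-degenerate quadratic forms. Its critical set is the intersection of the two null cones, which has codimension two.
\qed

\section{Proofs of auxiliary results}
\label{auxs}

\subsection{Proof of Lemma~\ref{roots}}
(i) Since $pA^{-1}$ is polynomial, a solution of $A(\xi',\partial_t)U=0$ also solves $p(\xi',\partial_t)U=0$. The roots of $p$ are simple, so $U=\sum e^{\tau_jt}a_j$, and then necessarily $a_j\in K_j$. Thus $\sum\dim K_j=2mr$. Each summand is upper semicontinuous in $(x,\xi')$, and hence locally constant. Clearly $\dim K_j^*=\dim K_j$.

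If the pairing were degenerate, there would be a non-zero $a\in K_j$ and a vector $a'$ with $\partial_\tau A\,a+Aa'=0$ at $(\xi',\tau_j)$. Then $e^{\tau_jt}(ta+a')$ would be a solution, which we have just excluded.

(ii) By part~(i), the vectors
\begin{equation}
\label{span}
(a,\tau_ja,\dots,\tau_j^{2m-1}a),\qquad a\in K_j,\quad j=1,\dots,d,
\end{equation}
span $\C^{2mr}$, the space of initial values. Hence the coefficients of $F$ with respect to $\tau$ vanish at every regular $\xi'$, and so they vanish identically.

(iii) The leading coefficient of $A$ in its last variable is the constant invertible matrix $A(e_n)$. Divide $F$ on the right by $A(\xi',\tau)$ as a polynomial in $\tau$. Then divide the remainder on the left by $A(\xi',\sigma)$ as a polynomial in $\sigma$, which does not raise the degree in $\tau$. We obtain
$$
F=A(\xi',\sigma)S-S'A(\xi',\tau)+\sum_{i,j<2m}F_{ij}(\xi')\tau^i\sigma^j .
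$$
Division preserves homogeneity, so $S$ and $S'$ are linear. For regular $\xi'$ the matrices $F_{ij}$ define a bilinear form on $\C^{2mr}$. By hypothesis it vanishes when one argument is a vector~\eqref{span} and the other is an analogous vector for $A^\top$. Both families span, so all $F_{ij}$ are zero.
\qed

\subsection{Proof of Lemma~\ref{normal}}
Let $\mathcal V\subset\C^n$ be the cone $p=0$, and let $\mathcal V_0$ be its part lying over regular covectors. The complement of $\mathcal V_0$ is a nowhere dense analytic subset of $\mathcal V$. We first claim that a holomorphic function $\mu$ on $\mathcal V_0$ that is homogeneous of degree one and satisfies $\abs{\mu(\xi)}\leqslant C\abs{\xi}$ is the restriction of a linear form.

The singular set of the hypersurface $\mathcal V$ has codimension at least two in $\mathcal V$, so $\mathcal V$ is a normal complex space by Serre's criterion. On a normal space, a locally bounded holomorphic function defined off a nowhere dense analytic subset extends holomorphically, see~\cite[Chapter~7]{GR}. Near the origin $\mu$ is therefore the restriction of a holomorphic function on an open subset of $\C^n$. Restricting to the lines of the cone, we see that $\mu$ coincides with the linear part of that function. This proves the claim.

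Part~(i) follows at once. The scalar by which $S(\xi)$ acts on $\ker A(\xi)$ satisfies the hypotheses of the claim, so it is a linear form $\ell$. Then $S-\ell\Id$ vanishes by Lemma~\ref{roots}(ii).

For part~(ii), note first that over $i\theta$, with $\theta$ real and non-zero, there are roots with real parts of both signs. Indeed, the number of roots with negative real part is constant on the connected set $\R^{n-1}\setminus\{0\}$, and replacing $\theta$ by $-\theta$ changes the sign of every root.

Call two roots over a regular covector {\em equivalent} if, along every regular path to a point of $i\R^{n-1}$, they continue to roots whose real parts have the same sign. This is an equivalence relation, and it is preserved by continuation. For $(\xi',\tau)\in\mathcal V_0$ let $\mu(\xi',\tau)$ be the arithmetic mean of the roots equivalent to $\tau$. This function is holomorphic and $O(\abs{\xi})$. Continuation along complex multiples of $\xi'$ shows that it is homogeneous of degree one. By the claim, $\mu=\alpha\tau+\beta\cdot\xi'$.

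If some class contained two roots, then $\alpha$ would vanish, and $\mu$ would take a single value over each $\xi'$. But over a regular point $i\theta$ the real parts of $\mu$ and $\tau$ have the same sign, and both signs occur. Hence every class is a single root.

Any two distinct roots can therefore be continued to roots over some $i\theta$ whose real parts have opposite signs. If the signs come in the wrong order, append the path $e^{i\varphi}i\theta$, where $0\leqslant\varphi\leqslant\pi$, which reverses both.
\qed

\subsection{Proof of Lemma~\ref{layer}}
Consider the problem $A(x',0,i\theta,\partial_s)U=F$ on the half-line, with $\partial_s^jU(0)$ prescribed for $j<m$. By strong ellipticity and Plancherel's theorem, the associated form is coercive on $H_0^m(0,\infty)$. So the problem has a unique solution in $H^m$. The equation has no purely imaginary characteristic roots. Variation of constants then shows that $U$ is rapidly decreasing with all derivatives, and smooth in $x'$, provided the data are.

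Substitute the sum defining $u_\lambda$ into $P$, put $s=\lambda t$, and expand the coefficients in Taylor series in $t$. Collecting powers of $\lambda$ gives the stated problem for $U_0$. For $j\geqslant1$ it gives a problem of the type above for $U_j$, with zero Dirichlet data and a right-hand side determined by $U_0,\dots,U_{j-1}$. The cut-off function contributes $O(\lambda^{-\infty})$. With sufficiently many terms we obtain $\|Pu_\lambda\|_{L^2}=O(\lambda^{-L})$. The estimate for $u_\lambda-u_{f_\lambda}\in H_0^m$ follows because $P:H_0^m\to H^{-m}$ is an isomorphism.
\qed

\subsection{Proof of Lemma~\ref{runge}}
We use the duality argument of Lax and Malgrange. Let $Y\subset M\setminus\bar\Gamma$ be a finite set. Let $z$ be a real-analytic solution of $Pz=0$ near $Y$, with zero Dirichlet data near the boundary points of $Y$. By the Cauchy--Kovalevskaya theorem, such solutions realise all the jets named in the lemma. It is therefore enough to show that a linear functional $\mathcal L$ of finite jets at $Y$ that annihilates every $u_f$ also annihilates $z$.

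Let $D$ be a union of small disjoint closed balls and half-balls centred at the points of $Y$. We choose it disjoint from $\bar\Gamma$, with connected complement, and so that $z$ is defined near $D$. Let $\eta$ be a smooth function equal to one outside $D$ and to zero near $Y$. Denote by $G$ the inverse of $P:H_0^m\to H^{-m}$. By local elliptic regularity the functional $F\mapsto\mathcal L(G(\eta F))$ is bounded on $H^{-m}$. So it equals $\langle F,v\rangle$ for some $v\in H^m_0$.

Let $w$ be a smooth section supported in $M\setminus D$, with $f=\gamma w\in\mathcal D(\Gamma)$. Then $GPw=w-u_f$, and
$$
\fa(w,v)=\langle Pw,v\rangle=\mathcal L(w-u_f)=0 .
$$
Thus $P^\top v=0$ in the interior of $M\setminus D$, and $v$ vanishes near $\Gamma$ by~(H). By analyticity $v=0$ on $M\setminus D$.

Now let $\chi$ be a cut-off function supported in the domain of $z$ and equal to one near $D$. Then $\chi z\in H^m_0$, and $P(\chi z)$ is supported in $M\setminus D$. Hence $\mathcal L(z)=\langle P(\chi z),v\rangle=0$.
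\qed

\subsection{Proof of Proposition~\ref{generic}}
Let $\mathcal W$ be the space of complex $r\times r$ matrices in the first case, and of complex symmetric matrices in the other two. For every complex $\xi\ne0$, the evaluation $A\mapsto A(\xi)$ maps the complexification $\mathcal S_\C$ onto $\mathcal W$. This is clear in the first two cases. In elasticity we have $m=1$, $r=n$, and $b\cdot A(\xi)a=-C(a\odot\xi,b\odot\xi)$, where $C$ is an arbitrary symmetric bilinear form on symmetric $2$-tensors. Surjectivity follows because $a\mapsto a\odot\xi$ is injective.

Fix a coordinate subspace $\C^3\subset\C^n$. By parametric transversality there is $A\in\mathcal S_\C$ whose restriction to $\C^3\setminus\{0\}$ is transverse to all rank strata of $\mathcal W$. The strata of corank at least two have codimension at least three. Their preimages are thus discrete and invariant under dilations, and so are empty. On the stratum of corank one the differential of the determinant does not vanish. By Euler's identity, it follows that the restriction of $\det A$ to $\C^3$ has no critical points other than the origin.

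Hence the resultant of the three partial derivatives of this restriction is a non-zero polynomial on $\mathcal S_\C$, and therefore on $\mathcal S$. Wherever it does not vanish, the critical cone of $\det A$ meets $\C^3$ only at the origin, and so has codimension at least three.
\qed

\begin{thebibliography}{99}

\bibitem{BLU} L.~Busch, T.~Liimatainen, G.~Uhlmann, {\em Density of products of solutions and the linearized Calder\'on problem in an analytic background.} arXiv:2610.19288.

\bibitem{CFKU} C.~I.~C\^arstea, A.~Feizmohammadi, K.~Krupchyk, G.~Uhlmann, {\em The anisotropic Calder\'on problem and its linearizations from local boundary measurements.} arXiv:2612.32591.

\bibitem{CHN} C.~I.~C\^arstea, N.~Honda, G.~Nakamura, {\em Uniqueness in the inverse boundary value problem for piecewise homogeneous anisotropic elasticity.} SIAM J. Math. Anal. {\bf 50} (2018).

\bibitem{CLLT} C.~I.~C\^arstea, T.~Liimatainen, Y.-H.~Lin, W.~Trad, {\em The conformal Poisson embedding method for the anisotropic Calder\'on problem with a potential.} arXiv:2610.13592.

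\bibitem{Cek} M.~Ceki\'c, {\em The Calder\'on problem for connections}, arXiv:1610.02985; {\em Calder\'on problem for Yang--Mills connections}, arXiv:1704.01362.

\bibitem{De} N.~Dencker, {\em On the propagation of polarization sets for systems of real principal type.} J. Funct. Anal. {\bf 46} (1982), 351--372.

\bibitem{GK} R.~Gabdurakhmanov, G.~Kokarev, {\em On Calderon's problem for the connection Laplacian.} Proc. Roy. Soc. Edinburgh Sect. A (2024), doi:10.1017/prm.2023.127; arXiv:2112.13419.

\bibitem{GR} H.~Grauert, R.~Remmert, {\em Coherent analytic sheaves.} Springer, 1984.

\bibitem{HILV} M.~V.~de~Hoop, J.~Ilmavirta, M.~Lassas, A.~V\'arilly-Alvarado, {\em Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization.} arXiv:2307.03312.

\bibitem{ISSW} J.~Ilmavirta, M.~Salo, H.~Schl\"uter, D.~Windisch, {\em Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map.} arXiv:2611.04856.

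\bibitem{KV} R.~Kohn, M.~Vogelius, {\em Determining conductivity by boundary measurements.} Comm. Pure Appl. Math. {\bf 37} (1984), 289--298.

\bibitem{LLS20} M.~Lassas, T.~Liimatainen, M.~Salo, {\em The Poisson embedding approach to the Calder\'on problem.} Math. Ann. {\bf 377} (2020), 19--67.

\bibitem{LLS22} M.~Lassas, T.~Liimatainen, M.~Salo, {\em The Calder\'on problem for the conformal Laplacian.} Comm. Anal. Geom. {\bf 30} (2022).

\bibitem{LTU} M.~Lassas, M.~Taylor, G.~Uhlmann, {\em The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary.} Comm. Anal. Geom. {\bf 11} (2003), 207--221.

\bibitem{LaU} M.~Lassas, G.~Uhlmann, {\em On determining a Riemannian manifold from the Dirichlet-to-Neumann map.} Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001), 771--787.

\bibitem{LeU} J.~M.~Lee, G.~Uhlmann, {\em Determining anisotropic real-analytic conductivities by boundary measurements.} Comm. Pure Appl. Math. {\bf 42} (1989), 1097--1112.

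\bibitem{MN} C.~B.~Morrey, L.~Nirenberg, {\em On the analyticity of the solutions of linear elliptic systems of partial differential equations.} Comm. Pure Appl. Math. {\bf 10} (1957), 271--290.

\bibitem{NTU} G.~Nakamura, K.~Tanuma, G.~Uhlmann, {\em Layer stripping for a transversely isotropic elastic medium.} SIAM J. Appl. Math. {\bf 59} (1999).

\bibitem{NU} G.~Nakamura, G.~Uhlmann, {\em Inverse problems at the boundary for an elastic medium.} SIAM J. Math. Anal. {\bf 26} (1995), 263--279.

\bibitem{O1} OpenAI, {\em Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch.} Preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, {\em Determination of a metric and a unitary connection from one boundary patch.} Preprint, 2026, github.com/openai/math.

\bibitem{O3} OpenAI, {\em Global uniqueness for the smooth isotropic elasticity inverse problem.} Preprint, 2026, github.com/openai/math.

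\bibitem{Su} T.~Sunada, {\em Riemannian coverings and isospectral manifolds.} Ann. of Math. {\bf 121} (1985), 169--186.

\end{thebibliography}

\end{document}
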